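\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amsmath,mathrsfs,amssymb}

\newcommand{\im}{\mathrm{i}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hp}{\mathscr{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Local interpolation for $p>2$]{Local interpolation in\\
$H^p$ spaces of Dirichlet series for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Hp^p$ be the Hardy space of ordinary Dirichlet series. For every
$2<p<\infty$, we give a necessary and sufficient condition for a bounded
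sequence in the half-plane $\sigma>1/2$ to be interpolating for $\Hp^p$.
Apart from separation, the condition involves only covering numbers of subsets
of the sequence, which are tested against a Gaussian capacity. The critical
dimension is $\log(p/2)/(p/2-1)$. At this dimension the law of the iterated
logarithm intervenes, and no weighted form of Carleson's box condition
describes the interpolating sequences.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the local function theory of the space $\Hp^p$,
obtained by completing the Dirichlet polynomials
\[ f(s)=\sum_\nu a_\nu \nu^{-s},\qquad s=\sigma+\im t, \]
in the norm
\[ \norm{f}_p=\Big\|\sum_\nu a_\nu\chi_\nu\Big\|_{L^p(\T^\infty)}. \]
Here $\chi=(\chi_P)$ has one coordinate for each prime $P$, and $\chi_\nu$ is
its completely multiplicative extension. Background may be found in
\cite{hls97} and \cite{bayart02}. We identify $f$ with the corresponding
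polynomial in $\chi$, so that $f(s)$ is the value at the point $(P^{-s})$. The
sharp estimate of Cole and Gamelin \cite{cg86},
\begin{equation}\label{cg}
\Big|\sum_\nu a_\nu z_\nu\Big|^p\le \norm{f}_p^p\prod_P(1-|z_P|^2)^{-1},
\qquad |z_P|<1,
\end{equation}
shows that evaluation at $s$ has norm $\zeta(2\sigma)^{1/p}$ when $\sigma>1/2$.

Olsen and Seip \cite{os08} proved that the bounded interpolating sequences for
$\Hp^2$ are those of the classical Hardy space of the half-plane $\sigma>1/2$.
Their theorem was extended to other Hilbert spaces in \cite{olsen11}, and to
traces on bounded Blaschke sequences in \cite{seip13}, which also has partial
results on zeros for $p>2$. By taking powers, one sees that bounded classical
interpolating sequences are interpolating for $\Hp^p$ when $2/p$ is an integer
\cite{bqs16,bbss19}. The problem of other exponents is raised in
\cite[Section 2]{ss16} and \cite[Section 2]{bbss19}. The local embedding
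inequality on which \cite{os08} rests has recently been established for all
$p>2$ by Chen, Fang, Guo, Hou, Shao, and Zhou \cite{chen26}. One might
therefore expect the classical description to persist in that range.

We will describe the bounded interpolating sequences for $\Hp^p$ for every
$2<p<\infty$, and the answer is of a different kind. The reason can be seen in
Weissler's inequality \cite{weissler80,bayart02},
\begin{equation}\label{weissler}
\norm{f}_p^2\le\sum_\nu|a_\nu|^2(p/2)^{\Omega(\nu)},
\end{equation}
where $\Omega(\nu)$ is the number of prime factors of $\nu$ counted with
multiplicity. To interpolate on a large cluster of points, one needs peak
functions whose $L^2$ norms are much smaller than their $L^p$ norms. By
\eqref{weissler}, such functions must use integers with many prime factors. But
a function carried by integers with too many prime factors cannot have a peak of
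the maximal height allowed by \eqref{cg}. Our main theorem says that this
conflict, considered at all scales simultaneously, is the only obstruction to
interpolation on a bounded separated sequence.

The theorem is stated in Section~2 and proved in Sections~3--5. The proof does
not use the embedding theorem of \cite{chen26}. In Section~6 we derive explicit
counting conditions, and Section~7 collects some consequences and the questions
that remain.

\section{Local interpolation in $\Hp^p$}

Throughout the paper, $2<p<\infty$ and
\[ q=\frac2p,\qquad
\alpha=\frac{\log(p/2)}{p/2-1}=\frac{q\log(1/q)}{1-q}. \]
Both numbers lie in $(0,1)$. Let $S$ be a bounded sequence of distinct points
$s_j=1/2+\delta_j+\im t_j$ with $\delta_j>0$. We call $S$ \emph{interpolating
for $\Hp^p$} if the problem $f(s_j)=a_j$ can be solved in $\Hp^p$ whenever
\[ \norm{a}_S^p:=\sum_j|a_j|^p\delta_j<\infty, \]
and \emph{separated} if $\inf_{j\ne l}|s_j-s_l|/\delta_j>0$.

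For $n\ge1$, the $n$th \emph{generation} of $S$ is
$S_n=\{s_j: e^{-n-1}<\delta_j\le e^{-n}\}$. Given a nonempty finite set
$J\subset S_n$, let $N_J(d)$ be the least number of intervals of length
$e^{d-n}$ needed to cover the ordinates of its points, and set
\[ \kappa_J(d)=\frac q\alpha\,\log\frac{|J|}{N_J(d)},\qquad d=1,\dots,n. \]

For a holomorphic polynomial $F$ on $\C^n$, we let $\norm F_p$ be its $L^p$
norm with respect to the Gaussian density $\pi^{-n}e^{-|z|^2}$, and we put
\[ \Lambda F=e^{-n/p}F(\one),\qquad \one=(1,\dots,1). \]
For a multi-index $k$, write $|k|_d=k_1+\dots+k_d$. Given
$\kappa=(\kappa(d))_{d=1}^n$ in $\R^n$, we say that $F$ has \emph{order
$\kappa$} if each of its monomials $z^k$ satisfies $|k|_d\ge\kappa(d)$ for all
$d$. In other words, $F$ vanishes to order at least $\kappa(d)$ on the subspace
$z_1=\dots=z_d=0$. We define
\[ \capa_p(\kappa)=\sup\{|\Lambda F|:\ F\text{ has order }\kappa,\
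\norm F_p\le1\}. \]
This number lies in $[0,1]$. It is an $L^p$ relative of the partial density
functions of complex geometry \cite{rs17}.

\begin{theorem}\label{main}
Let $2<p<\infty$. A bounded sequence $S$ is interpolating for $\Hp^p$ if and
only if it is separated and there is a constant $C>0$ such that
\begin{equation}\label{cond}
\capa_p(\kappa_J-C)\ge 1/C
\end{equation}
for every $n$ and every nonempty $J\subset S_n$. In that case the interpolation
can be carried out by a bounded linear operator.
\end{theorem}

To see what \eqref{cond} means, let $M_S(d)$ be the largest number of points in
a single generation $S_n$, $n\ge d$, whose ordinates lie in an interval of
length $e^{d-n}$. Separation gives $M_S(d)\le Ce^d$, and classical
interpolating sequences can attain this order. Set
$\Theta(d)=\sqrt{d\log\log(d+3)}$.

\begin{corollary}\label{count}
Let $S$ be bounded and separated.

\textup{(a)} If $S$ is interpolating for $\Hp^p$, then
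$\log M_S(d)\le\alpha d+O(\sqrt d)$. For every $A$, there is such a sequence
with $\log M_S(d)\ge\alpha d+A\sqrt d$ for all large $d$.

\textup{(b)} If $\log M_S(d)\le\alpha d-A\,\Theta(d)+O(1)$ for some
$A>\alpha\sqrt p$, then $S$ is interpolating for $\Hp^p$. This implication is
false for $A=\alpha/\sqrt2$.
\end{corollary}

Below, positive constants $c$ and $C$ may depend on $p$, $S$, and parameters
already fixed, but never on $n$, $d$, $j$, or $J$. The only information we need
about the primes is the prime number theorem in the forms
\begin{equation}\label{pnt}
\sum_{\log P\le u}\frac1P=\log u+\mathrm{const}+O(u^{-2}),\qquad
\sum_{\log P\le u}\frac{\log P}P=u+\mathrm{const}+O(u^{-2}).
\end{equation}
For $m\ge0$, put $\mathcal P_m=\{P:e^{m-1}<\log P\le e^m\}$ and
$\mu_m=\sum_{P\in\mathcal P_m}1/P=1+O(e^{-2m})$. When dealing with $S_n$, we
say that the primes in $\mathcal P_{n-d}$ have \emph{index} $d$; they will
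correspond to the variable $z_d$. With $b$ a large fixed integer and
$n'=n-\lceil3\log n\rceil-1$, we call a prime \emph{large}, \emph{middle}, or
\emph{small} according as its index satisfies $d\le b$, $b<d\le n'$, or $d>n'$.
Note that middle primes exceed $\exp(n^3)$.

\section{Polynomials with prescribed orders of vanishing}

We first collect some standard facts about the Gaussian norm. The function
$F_x(z)=F(x+z)e^{-q\langle z,x\rangle-|x|^2/p}$ has the same norm as $F$. Since
$|F_x(0)|$ and $|\nabla F_x(0)|$ are at most $\norm{F_x}_2\le\norm F_p$, we have
\begin{gather}
|F(x)|\le e^{|x|^2/p}\norm F_p,\qquad x\in\C^n,\label{point}\\
\big|F(x)e^{-|x|^2/p}-\Lambda F\big|\le|x-\one|\,\norm F_p,\qquad x\in\R^n.
\label{lip}
\end{gather}
The first bound holds also for $p=2$ and for polynomials with values in a
Hilbert space. Together with the Schwarz lemma, it gives
\begin{equation}\label{schwarz}
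|F(z)-F(\one)|\le C\epsilon\, e^{n/p}\norm F_p\quad\text{if}\quad
\sum_d|z_d-1|\le\epsilon\le1.
\end{equation}
To \emph{freeze} $a$ of the variables will mean to set them equal to $1$ and
multiply by $e^{-a/p}$. This preserves $\Lambda F$ and does not increase the
norm. To \emph{add} a variable $z$ will mean to multiply by a Taylor polynomial
of $e^{qz-1/p}$. This changes $\Lambda F$ and $\norm F_p$ as little as we please.

Janson's analogue \cite{janson83} of \eqref{weissler} states that, for
$F=\sum c_kz^k$,
\begin{equation}\label{janson}
\norm F_p^2\le\norm F_*^2:=\sum_k|c_k|^2\,k!\,q^{-|k|}.
\end{equation}
If $v$ is an integer vector, then rotation invariance shows that the projection
onto the monomials with $v\cdot k=h$ is a contraction on $L^p$. By M.~Riesz's
theorem, the projection onto those with $v\cdot k\ge h$ has norm bounded in
terms of $p$ alone.

Finally, suppose that the degrees of the monomials of $F$ in a given group of
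$a$ variables are all at least $qa+h$, or all at most $qa-h$, where $h\ge0$.
Then freezing this group gives a polynomial of norm at most
\begin{equation}\label{tail}
\exp\big(-c\min(h,h^2/a)\big)\norm F_p.
\end{equation}
Indeed, we may assume that there are no other variables. The maximum principle
for $\tau\mapsto F(\tau\one)$ and \eqref{point} on the circle $|\tau|=e^x$ give
$|F(\one)|\le\exp(-qax-h|x|+ae^{2x}/p)\norm F_p$, with $x>0$ in the first case
and $x<0$ in the second. We take $|x|=c\min(1,h/a)$. In particular,
\begin{equation}\label{single}
\capa_p(\kappa)\ge c_0\quad\Longrightarrow\quad
\kappa(d)\le qd+C(c_0)\sqrt d.
\end{equation}

The next lemma shows that a lower bound for the capacity improves itself. This
will absorb all the losses made in the two halves of the proof of the theorem.
Divide the positive integers into \emph{blocks} $B_i=((i-1)^5,i^5]$, of length
$\ell_i\asymp i^4$. Divide $B_i$ into at most $i^{0.7}$ intervals of length
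$O(i^{3.3})$, called \emph{segments}. Put
\[ \kappa^*(d)=\max\{\kappa(d')+q(d-d'):\ d'\le n\text{ lies in the segment of }
d\}\ge\kappa(d). \]
Let $\norm F_{(d)}$ be the mixed norm obtained by taking first the $L^2$ norm
in $z_1,\dots,z_d$ and then the $L^p$ norm in the other variables. Thus
$\norm F_{(0)}=\norm F_p$.

\begin{lemma}\label{improve}
Suppose $\kappa\in\R^n$ and $\capa_p(\kappa)\ge c_0>0$. Then there is a
polynomial $G$ on $\C^n$ of degree at most $Cn$, with $\Lambda G=1$ and
$\norm G_p\le C$, which has order $(\kappa^*(d)+d^{0.4}-C)_d$ and satisfies
\[ \norm G_{(d)}^2\le Cq^{\kappa^*(d)+d^{0.4}},\qquad 1\le d\le n. \]
Here $C$ depends only on $p$ and $c_0$.
\end{lemma}

\begin{proof}
Take $F$ of order $\kappa$ with $\Lambda F=1$ and $\norm F_p<2/c_0$. We add
variables to complete the last block, and freeze them again at the end.

Let $i_0$ be a large constant. By \eqref{single}, the assertions for
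$d\le i_0^5$ follow from $\norm G_p\le C$, and if $n\le i_0^5$, a constant $G$
will do. Otherwise, discard the monomials whose degree in the first $i_0^5$
variables exceeds $K$, and freeze these variables. By \eqref{tail}, $\Lambda F$
changes by less than $1/10$ if $K=K(i_0,c_0)$ is large, while the norm remains
bounded independently of $i_0$ and $K$.

We now perform three linear operations in each block $B_i$ with $i>i_0$. By
Fubini's theorem, we may ignore the other variables when estimating their
norms. Write $\ell=\ell_i$ and $u=i^{2.4}$, number the variables in the block
from $1$ to $\ell$, and let $\xi$ be their mean. For $h\ge1$, Stirling's
formula gives
\begin{equation}\label{stirling}
\Big(\frac h{eq\ell}\Big)^{h/2}\le\norm{\xi^h}_p\le\norm{\xi^h}_*
\le Ch^{1/4}\Big(\frac h{eq\ell}\Big)^{h/2}.
\end{equation}

\emph{First operation.} In each segment, mark a position $d^*\le n$ (if there is
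any) at which $\kappa(d)-qd$ is maximal. Let $R$ retain the monomials with
$|k|_a\le a|k|/\ell+u$ for all marked positions $a$ in the block. Let
$DF=F(\xi,\dots,\xi)$; this is the conditional expectation given $\xi$. With
$w=\lceil i^{3.1}\rceil$, let $\Phi$ be the Fej\'er multiplier
\[ \Phi\xi^h=\big(1-|h-\lfloor q\ell\rfloor|/w\big)_+\,\xi^h. \]
The operation is $\Phi DR$. Both $D$ and $\Phi$ are contractions, and
$\Lambda D=\Lambda$. Also, $I-\Phi$ is the average over $0\le v<w$ of the
projections onto the degrees $|h-\lfloor q\ell\rfloor|>v$, so \eqref{tail} gives
$\norm{\Lambda-\Lambda\Phi D}\le C\sqrt\ell/w\le Ci^{-1.1}$.

We claim that $\norm{\Phi D(I-R)}\le Ci^{-2}$. Only degrees $h=|k|\le\ell$
matter. Sort the monomials of $(I-R)F$ by the first marked $a$ at which the
inequality fails, and by the values of $|k|_a$ and $h$. This gives $O(\ell^3)$
pieces $E$, each with $\norm E_p\le C^{i^{0.7}}\norm F_p$. Apply \eqref{point}
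to $E$ at the point whose first $a$ coordinates are $\tau e^{x(1-a/\ell)}$ and
whose other coordinates are $\tau e^{-xa/\ell}$, where $\tau^2=h/(q\ell)$ and
$0<x<1$. The result is
\[ |E(\one)|\le(eq\ell/h)^{h/2}e^{-xu+C\ell x^2}\norm E_p. \]
Since $DE=E(\one)\xi^h$, the choice $x=cu/\ell$ and \eqref{stirling} give
$\norm{DE}_p\le C\ell^{1/4}e^{-ci^{0.8}}\norm E_p$, and the claim follows. Thus
the first operation has norm $1+O(i^{-2})$ and changes $\Lambda F$ by
$O(i^{-1.1})\norm F_p$.

\emph{Second operation.} Put $m=m_i=\lceil i^{1.45}\rceil$ and
$\lambda=\lambda_i=(1-m/(q\ell))^{1/2}$, and replace $F(\xi)$ by
$e^{m/2}\xi^mF(\lambda\xi)$. The density of $\xi$ is
$(\ell/\pi)e^{-\ell|\xi|^2}$, and $(e|\xi|^2)^{m/q}\le e^{m|\xi|^2/q}$. A change
of variables therefore shows that the norm of this operation is at most
$\lambda^{-q}=1+O(i^{-2})$. When it has been performed in all blocks, the new
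value of $\Lambda F$ is the old value of $F(x)e^{-|x|^2/p}$, where
$x_d=\lambda_i$ for $d$ in $B_i$. We control the change by \eqref{lip}, since
\[ |x-\one|^2\le C\sum_{i>i_0}m_i^2/\ell_i\le C\sum_{i>i_0}i^{-1.1}. \]

\emph{Third operation.} All powers $\xi^h$ now present have $h\le\ell$. Replace
$\xi^h$ by the sum $H_h$ of those terms in its expansion for which
$|k|_a\ge ah/\ell-u$ for every $a\le\ell$. The ratio
$\norm{\xi^h-H_h}_*^2/\norm{\xi^h}_*^2$ is the probability that one of these
inequalities fails when $h$ balls are thrown at random into $\ell$ boxes. By
Hoeffding's inequality, it is at most $\ell e^{-2u^2/\ell}$. In view of
\eqref{janson} and \eqref{stirling}, the third operation differs from the
identity by $O(i^{-2})$ in norm.

If $i_0$ is large, the resulting polynomial has bounded norm, and its
$\Lambda$-value has modulus at least $1/2$. We regard it as a polynomial also
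in the first $i_0^5$ variables, and normalize it to obtain $G$.

Consider a monomial $z^k$ of $G$. It comes from a monomial of the original $F$
which survived the truncation and every $R$, and whose degree $h_i$ in $B_i$
satisfies $|h_i-q\ell_i|\le Ci^{3.1}$. Let $d\in B_i$, $i>i_0$, let $d^*$ be the
marked point in its segment, and let $a$, $a^*$ be their positions in $B_i$.
With sums taken over $i_0<i'<i$, we have
\[ \kappa(d^*)\le K+\sum h_{i'}+\frac{a^*h_i}{\ell_i}+u,\qquad
|k|_d\ge\sum(h_{i'}+m_{i'})+\frac{ah_i}{\ell_i}-u. \]
Since $|a-a^*|\le Ci^{3.3}$, we have
$(a-a^*)h_i/\ell_i=q(d-d^*)+O(i^{2.4})$. Hence
\begin{equation}\label{gain}
|k|_d\ge N:=\kappa^*(d)+ci^{2.45}-C.
\end{equation}
As $d^{0.4}\le i^2$, the polynomial $G$ has the required order.

To estimate $\norm G_{(d)}$, write $G=\sum HG_H$, where $H$ runs over products
of one $H_h$ from each of $B_{i_0+1},\dots,B_i$, and $G_H\ne0$ depends on later
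blocks. There are $e^{O(i\log i)}$ terms, and
$\norm H_p\norm{G_H}_p\le\norm G_p$. By \eqref{stirling} and the estimate for
the third operation, $\norm H_*\le e^{O(i\log i)}\norm H_p$. Expand $H$ in
monomials in the first $d$ variables. The triangle inequality in $L^{p/2}$,
\eqref{janson} applied to the coefficients, and \eqref{gain} give
$\norm H_{(d)}^2\le q^N\norm H_*^2$. Thus
$\norm G_{(d)}^2\le e^{O(i\log i)}q^N$, which is more than we need.
\end{proof}

\section{Necessity of the condition}

The passage from Dirichlet polynomials to Gaussian polynomials is provided by
the following lemma.

\begin{lemma}\label{transfer}
Let $b$ be fixed and $n$ large, and let $g$ be a polynomial in the middle
primes with $\norm g_p\le1$. There is a polynomial $F_1$ in the variables
$z_d$, $b<d\le n'$, such that, uniformly in $g$,
\[ \norm{F_1}_p\le C,\qquad F_1(\one)=g(1/2)+o(e^{n'/p}). \]
Moreover, $z^k$ occurs in $F_1$ only if $g$ has a monomial whose degree in the
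primes of index $d$ is $k_d$ for every $d$.
\end{lemma}

\begin{proof}
Put $D=n'-b$ and define an isometry $U$ on $\C^D$ by
$(Uz)_P=z_d(\mu_{n-d}P)^{-1/2}$ for $P$ of index $d$. Its entries are at most
$\epsilon=e^{-n^3/3}$. Let $g^\flat$ be the multilinear (square-free) part of
$g$, and set $F=g^\flat\circ U$. The Gaussian and toral $L^2$ norms of
$g^\flat$ agree, so $\norm F_2\le1$. Let $X=U^*\chi$, and let $Z$ be a standard
Gaussian vector in $\C^D$, with density $\gamma$.

For $w\in\C$, consider the vectors
\[ v=\Big(\int_\T\tau^he^{2\im\re(\tau\bar w)}\,\frac{|\mathrm d\tau|}{2\pi}
\Big)_{h\ge0},\qquad v'=e^{-|w|^2}(1,\im w,0,0,\dots) \]
in $\ell^2$. Each of the numbers $|v|^2$, $|v'|^2$, $\langle v,v'\rangle$ has
modulus at most $1$ and equals $1-|w|^2+O(|w|^4)$. Taking $w_P=(U\xi)_P$ with
$\xi\in\C^D$ and expanding the square, we get
$|\bigotimes v_P-\bigotimes v_P'|^2\le C\sum|w_P|^4\le C\epsilon^2|\xi|^4$. We
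pair these tensors with the coefficients of $g$. Since
$\E F(Z)e^{2\im\re\langle Z,\xi\rangle}=e^{-|\xi|^2}F(\im\xi)$, we find that
\begin{equation}\label{fourier}
\big|\E\, g\,e^{2\im\re\langle X,\xi\rangle}
-\E F(Z)e^{2\im\re\langle Z,\xi\rangle}\big|\le C\epsilon|\xi|^2.
\end{equation}

Put $\lambda=1-n^{-2}$ and $\eta=1-\lambda^2$, and introduce the Mehler kernel
\[ \psi_z(x)=(\pi\eta)^{-D}e^{-|z-\lambda x|^2/\eta}
=\pi^{-2D}\int_{\C^D}e^{-\eta|\xi|^2+2\im\re\langle\lambda x-z,\xi\rangle}
\dif\xi. \]
We have $\E F(Z)\psi_z(Z)=F(\lambda z)\gamma(z)$. Hence \eqref{fourier}, applied
to $g$ and to the constant $1$, gives
\[ |\E\, g\,\psi_z(X)-F(\lambda z)\gamma(z)|+|\E\psi_z(X)-\gamma(z)|
\le\epsilon e^{O(n\log n)}. \]
On the ball $\mathcal B=\{|z|^2\le n^{3/2}\}$, the right-hand side is less than
$\gamma(z)$. There H\"older's inequality yields
$|F(\lambda z)|^p\gamma(z)\le C\,\E|g|^p\psi_z(X)+C\gamma(z)$, and so
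\[ \int_{\mathcal B}|F(\lambda z)|^p\gamma(z)\dif z\le C. \]
Let $F_1$ consist of the terms of $F(\lambda z)$ of degree at most $3n$. Its
$L^p$ norm over $\mathcal B$ is bounded, by Riesz's theorem. By \eqref{janson}
with exponent $2p$, its $L^p$ norm over the complement is at most
$p^{3n/2}(2^ne^{-n^{3/2}/2})^{1/(2p)}=o(1)$.

Finally, let $z^0=(\sqrt{\mu_{n-d}})_d$, so that $|z^0|^2\le n$. By the
Cauchy--Schwarz inequality,
\[ |g(1/2)-F(z^0)|^2\le Ce^n\sum_{P>\exp(n^3)}P^{-2},\qquad
|F(z^0)-F_1(z^0/\lambda)|^2\le\sum_{h>3n}\frac{n^h}{h!}. \]
Both bounds tend to zero. Since $\sum_d|z^0_d/\lambda-1|=O(1/n)$, an appeal to
\eqref{schwarz} completes the proof.
\end{proof}

Assume now that $S$ is interpolating for $\Hp^p$. We apply the open mapping
theorem to the restriction operator, with the graph norm on its domain, and
find that the solutions may be chosen with $\norm f_p\le C\norm a_S$.
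Interpolating $1$ at $s_j$ and $0$ elsewhere, we see from \eqref{cg} and the
Schwarz lemma that $S$ is separated. In particular $\kappa_J(d)\le Cd$, so it
suffices to prove \eqref{cond} for large $n$.

Let $J\subset S_n$. We begin with an averaging device that goes back to Drury
\cite{drury70}. For each choice of signs $\varepsilon$, take a Dirichlet
polynomial with $f_\varepsilon(s_j)=\varepsilon_je^{n/p}$ on $J$ and
$\norm{f_\varepsilon}_p^p\le C|J|$. Let $g_j$ be the mean of
$\varepsilon_jf_\varepsilon$. Then $g_j(s_j)=e^{n/p}$, and Bessel's inequality
gives
\begin{equation}\label{drury}
\sum_J\norm{g_j}_p^p\le\Big\|\Big(\sum_J|g_j|^2\Big)^{1/2}\Big\|_p^p\le C|J|.
\end{equation}

We next move all the peaks to the point $1/2$. For $b<d\le n$, let $h_d$ be the
largest power of $2$ not exceeding $d^{-2}e^{d-n}$, and let $t_j(d)$ be the
left endpoint of the dyadic interval of length $h_d$ containing $t_j$. Define
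$\tilde g_j$ from $g_j$ by substituting $P^{-s_j}$ for $\chi_P$ if $P$ is
large, and $P^{-\im t_j(d)}\chi_P$ if $P$ has index $d>b$. Then
$\tilde g_j(1/2)$ is the value of $g_j$ at $(P^{-s_j}e^{\omega_P})$, where
$\omega_P=0$ for large primes and $|\omega_P|\le2d^{-2}$ for primes of index
$d>b$. By \eqref{cg}, the value of $g_j$ at $(P^{-s_j}e^{\tau\omega_P})$ is
$O(e^{n/p}\norm{g_j}_p)$ for complex $|\tau|\le b$, uniformly in $b$. The
Schwarz lemma gives
\[ |\tilde g_j(1/2)-e^{n/p}|\le Cb^{-1}e^{n/p}\norm{g_j}_p. \]
By \eqref{drury}, we may fix $b$ so that $g=|J|^{-1}\sum_J\tilde g_j$ satisfies
$|g(1/2)|\ge e^{n/p}/2$. By \eqref{cg}, the substitution in the large primes
has norm at most $C(b)$ on both $L^2$ and $L^p$. In particular, $\norm g_p\le C$.

The gain from averaging appears in the mixed norm $\norm g_{(d)}$, which now
means the $L^2$ norm in the primes of index at most $d$, followed by the $L^p$
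norm in the others. For $b<d\le n$, divide $J$ into groups $J'$ according to
the value of $t_j(d)$. There are $N\le Cd^2N_J(d)$ groups. Within a group, the
primes of index greater than $d$ are rotated in the same way for all $j$.
Therefore
\[ \Big\|\sum_{J'}\tilde g_j\Big\|_{(d)}\le
C|J'|^{1/2}\Big\|\Big(\sum_{J'}|g_j|^2\Big)^{1/2}\Big\|_p. \]
Since $p>2$, the $p$th powers of the norms on the right sum to at most $C|J|$.
H\"older's inequality gives
$|J|\,\norm g_{(d)}\le C|J|^{1/2+1/p}N^{1/2-1/p}$, and hence
\[ \norm g_{(d)}^2\le C(N/|J|)^{1-q}\le Cd^2q^{\kappa_J(d)}. \]

Put $\kappa(d)=\kappa_J(d)-A\log(d+1)$, with $A$ so large that $\kappa(d)\le0$
for $d\le b$. Say that a monomial fails at $d$ if its degree in the primes of
index at most $d$ is less than $\kappa(d)$. Let $g^{(d)}$ consist of the
monomials of $g$ that first fail at $d$. This selection involves only the
primes of index at most $d$. Using \eqref{weissler} in these variables, we get
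\[ \norm{g^{(d)}}_p\le q^{-\kappa(d)/2}\norm g_{(d)}\le Cd\,q^{A\log(d+1)/2}. \]
The sum over $d$ is as small as we please if $A$ is large. By \eqref{cg}, we
may thus remove all the $g^{(d)}$ and still have $\norm g_p\le C$ and
$|g(1/2)|\ge e^{n/p}/4$.

Now substitute $P^{-1/2}$ for the small primes, which by \eqref{cg} multiplies
the norm by at most $Ce^{(n-n')/p}$. Normalize and apply Lemma~\ref{transfer}.
We obtain a polynomial $F_1$ on $\C^{n'}$ of order $(\kappa(d))_{d\le n'}$, with
$\norm{F_1}_p\le C$ and $|\Lambda F_1|\ge c$. Since $S$ is bounded,
$N_J(n')\le Cn^3$, and so $\kappa_J(d)\le\kappa_J(n')+C\log n$ for $d>n'$.
Adding variables, we conclude that
\[ \capa_p\big((\kappa_J(d)-C\log(d+1))_{d\le n}\big)\ge c. \]
Lemma~\ref{improve} removes the logarithm, and \eqref{cond} follows.

\section{Sufficiency of the condition}

Assume that $S$ is separated and satisfies \eqref{cond}. Applying
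\eqref{single} to sets with $N_J(d)=1$, we get
\begin{equation}\label{sparse}
M_S(d)\le\exp(\alpha d+C\sqrt d).
\end{equation}
As $\alpha<1$, the masses $\delta_j$ at the points $s_j$ form a finite Carleson
measure. Hence $S$ is uniformly separated in the classical sense
\cite[Chapter VII]{garnett81}. We write $n_j=n$ when $s_j\in S_n$, and we
introduce the conjugate exponents $\rho=p/2$ and $r=1/(1-q)$. Note that
$q^r=e^{-\alpha/q}$.

The first step is to attach a Gaussian polynomial to each point. We use a
decomposition into uniform subsets, of a kind familiar from \cite{bourgain10}.

\begin{lemma}\label{assign}
For each $s_j\in S_n$ there is a polynomial $G_j$ on $\C^n$ of degree at most
$Cn$, with $\Lambda G_j=1$ and $\norm{G_j}_p\le C$, such that the numbers
$e_j(d)=\norm{G_j}_{(d)}^2$ satisfy
\begin{equation}\label{box}
\sum_{s_j\in S_n,\ t_j\in I}e_j(d)^r\le C\exp(-cd^{0.4})
\end{equation}
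whenever $0\le d\le n$ and $I$ is an interval of length $e^{d-n}$.
\end{lemma}

\begin{proof}
Let $\mathcal D_d$ be the family of dyadic intervals with length in
$(e^{d-n}/2,e^{d-n}]$. We write $E\cap I$ for the points of $E$ with ordinates
in $I$. Starting from the single class $S_n$, we go through the segments
$\Sigma$ (intersected with $[1,n]$) in increasing order, and split each current
class as follows.

Suppose $\Sigma\subset B_i$. Let the integer $h$ decrease from $Ci^5$ to
$-i^5$, and let $E$ be the part of the class not yet removed. At step $h$,
remove simultaneously all points lying in some $I\in\mathcal D_d$,
$d\in\Sigma$, with $|E\cap I|>e^{\alpha d+h}$. Give such a point the label
$(h,d')$, where $d'$ is the largest $d$ that serves for it. By separation,
nothing is removed at the first step, and nothing is left after the last. The
points with a common label form a new class. There are $O(i^{10})$ labels.

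A class with label $(h,d')$ has at most $e^{\alpha d+h+1}$ points in each
interval from $\mathcal D_d$, $d\in\Sigma$. It has more than $e^{\alpha d'+h}$
points in each interval from $\mathcal D_{d'}$ that it meets. Points of the
class that share an interval from $\mathcal D_d$, $d\in\Sigma$, receive the same
labels at all later segments. Both bounds therefore hold for the final classes
$J$. Consequently, for $I\in\mathcal D_d$,
\[ |J\cap I|\le e^{1+\alpha(d-d')}\frac{|J|}{N_J(d')}
\le e\,q^{-r\kappa_J^*(d)}. \]
For the same reason, at most $(Ci^{10})^{i^{1.7}}\le\exp(Cd^{0.35})$ final
classes meet $I$.

For $s_j\in J$, let $G_j$ be the polynomial obtained from Lemma~\ref{improve}
with $\kappa=\kappa_J-C$. Each class contributes at most $Cq^{rd^{0.4}}$ to the
sum over $I$, and \eqref{box} follows. For $d=0$, it follows from separation.
\end{proof}

To return from Gaussian variables to the torus, we use bisubharmonicity, in the
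spirit of Baernstein and Culverhouse \cite{bc02}.

\begin{lemma}\label{compare}
If a polynomial with values in a Hilbert space has degree at most one in each
variable, then its $L^p$ norm on the torus does not exceed its Gaussian $L^p$
norm.
\end{lemma}

\begin{proof}
We replace one variable at a time. It suffices to consider
$\phi(z)=(\tau+|z-z_0|^2)^\rho$ with $\tau>0$. For radial functions, we have
$\Delta^2[h(|z|^2)]=16(x^2h''(x))''$, where $x=|z|^2$. Since
\[ \big(x^2(\tau+x)^{\rho-2}\big)''
=(\tau+x)^{\rho-4}\big(2\tau^2+4(\rho-1)\tau x+\rho(\rho-1)x^2\big), \]
we have $\Delta^2\phi\ge0$. Let $h(x)$ be the mean of $\phi$ over the circle
$|z|^2=x$. Then $x^2h''$ is convex and vanishes with its derivative at $0$.
Thus $h$ is convex, and Jensen's inequality gives $h(1)\le\E h(|Z|^2)$ for a
standard complex Gaussian $Z$.
\end{proof}

\begin{lemma}\label{peaks}
If $n_0$ is large, then for each $j$ with $n_j\ge n_0$ there is a Dirichlet
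polynomial $g_j$ in the primes $P<\exp(1/\delta_j)$ such that $g_j(s_j)=1$,
$|g_j(s)|\le C$ for $\sigma\ge1/2$, and
\begin{equation}\label{square}
\Big\|\Big(\sum_j|a_jg_j|^2\Big)^{1/2}\Big\|_p\le C\norm a_S.
\end{equation}
\end{lemma}

\begin{proof}
Let $W_m$, $m\ge0$, be independent complex white noises on $\R$. Thus $W_m$ is
complex linear on $L^2(\R)$ and takes orthonormal vectors to independent
standard complex Gaussians. Let $\varphi(x)=x^{-1/2}$ on $(1/e,1]$ and
$\varphi=0$ elsewhere. Divide $(1/e,1]$ into consecutive intervals $I_P$, one
for each $P\in\mathcal P_m$ in increasing order, with
$\int_{I_P}\varphi^2=1/(\mu_mP)$. By \eqref{pnt},
\begin{equation}\label{match}
e^mx=\log P+O(e^{-m}),\qquad x\in I_P.
\end{equation}
The functions $\varphi_P=(\mu_mP)^{1/2}\varphi\,1_{I_P}$ are orthonormal, and
we set $Z_P=W_m(\varphi_P)$. Since $\hat\varphi(\xi)=O(1/|\xi|)$, there are unit
vectors $v_d$ with spectrum in $[-d^4,d^4]$ and
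$\norm{v_d-\varphi}_2\le Cd^{-2}$. They satisfy $\norm{v_d}_\infty\le Cd^2$.

For $s_j\in S_n$, let $G_j'$ be $G_j$ with the variables $z_d$ frozen for
$d\le b$ and $d>n'$. For $b<d\le n'$, put
$u_{j,d}(x)=\exp(\im t_je^{n-d}x)v_d(x)$ and $X_{j,d}=W_{n-d}(u_{j,d})$. Define
\[ \Gamma_j=G_j'\big((X_{j,d})_d\big)\,T_j,\qquad
T_j=\prod_{P\text{ small}}\frac{1+qP^{-1/2+\im t_j}Z_P}{(1+q/P)^{1/2}}. \]
By \eqref{janson}, $\norm{T_j}_p\le1$. Let $\E_{j,d}$ denote integration in the
variables $X_{j,d'}$ with $d'\le d$. Then \eqref{point}, with exponents $2$ and
$p$, gives
\begin{equation}\label{condexp}
\big\|\E_{j,d}|\Gamma_j|^2\big\|_\rho\le C(b)\,e_j(d),\qquad 0\le d\le n'.
\end{equation}

We claim that, for $\beta_j\ge0$,
\begin{equation}\label{gauss}
\Big\|\sum_j\beta_j|\Gamma_j|^2\Big\|_\rho\le M\norm\beta_{\ell^\rho}
\end{equation}
with $M\le C$. We may work with a finite set of indices and let $M$ be the best
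constant. For $s_j\in S_n$, define increasing sets of indices by
$K(j,0)=\emptyset$, $K(j,n')=\{l:n_l\le n\}$, and
\[ K(j,d)=\{l:\ n-d\le n_l\le n,\ |t_l-t_j|\le2d^4e^{d-n}\},\qquad 0<d<n'. \]
If $n_l\le n$ and $l\notin K(j,d)$, then the variables $X_{j,d'}$, $d'\le d$,
are orthogonal to all the Gaussians in $\Gamma_l$. Indeed, $T_l$ involves only
the $W_m$ with $m<n-n'$. If $\Gamma_l$ involves $W_{n-d'}$ at all, then
$n_l\ge n-d$, and the two spectra in question have radii at most $d^4$ and
centers more than $2d^4$ apart.

Write $x_j=\beta_j|\Gamma_j|^2$, and let $Y_{j,d}$ be the sum of the $x_l$ over
$K(j,d)\setminus K(j,d-1)$. Adding the terms in order of increasing generation,
we see that
\[ \Big(\sum_jx_j\Big)^\rho\le\rho\sum_jx_j\Big(\sum_dY_{j,d}\Big)^{\rho-1}
\le C\sum_{d\ge1}d^{2\rho}\sum_jx_jY_{j,d}^{\rho-1}. \]
By the independence just noted, \eqref{condexp}, and the definition of $M$,
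\[ \E\,x_jY_{j,d}^{\rho-1}=\E\big[(\E_{j,d-1}x_j)Y_{j,d}^{\rho-1}\big]
\le CM^{\rho-1}\beta_je_j(d-1)\Big(\sum_{l\in K(j,d)}\beta_l^\rho\Big)^{1/r}. \]
For fixed $l$ and $d$, the points $s_j$ with $l\in K(j,d)$ belong to $O(d)$
generations $S_n$. In each of them, their ordinates lie in $O(d^4)$ intervals of
length $e^{d-1-n}$. (This includes the case $d=n'$, because $S$ is bounded.)
H\"older's inequality in $j$ and \eqref{box} now give
\[ \E\Big(\sum_jx_j\Big)^\rho\le CM^{\rho-1}\norm\beta_{\ell^\rho}^\rho
\sum_{d\ge1}d^{2\rho+5}\exp(-cd^{0.4}). \]
Hence $M^\rho\le CM^{\rho-1}$, which proves the claim.

Inequality \eqref{gauss} persists when each $\Gamma_j$ is replaced by its
conditional expectation given $(Z_P)$. Because $G_j'$ is holomorphic, this
expectation is
\[ G_j'\big((L_{j,d})_d\big)\,T_j,\qquad
L_{j,d}=\sum_{P\in\mathcal P_{n-d}}\langle u_{j,d},\varphi_P\rangle Z_P. \]
We evaluate this polynomial at $Z_P=P^{-s_j}$. With $m=n-d$, \eqref{match} gives
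\[ \sum_{P\in\mathcal P_m}P^{-s_j}\varphi_P(x)
=\exp(-\im t_je^mx)\varphi(x)\big(1+O(e^{-d}+e^{-m})\big). \]
Thus $L_{j,d}=1+O(d^{-2}+e^{d-n})$ at this point, and these errors add up to
$O(b^{-1}+n^{-3})$. By \eqref{pnt}, $T_j\asymp e^{(n-n')/p}$ at the same point.
In view of \eqref{schwarz}, we may fix $b$ so that, for all large $n$, the value
of our polynomial has modulus at least $ce^{n/p}$.

Finally, we discard the part $R_j$ of $G_j'((L_{j,d})_d)$ that is not
multilinear in $(Z_P)$. The coefficients of $L_{j,d}$ have $\ell^2$ norm at most
$1$, and each is bounded by $Cd^2P^{-1/2}\le\epsilon=e^{-n^3/3}$. The
multinomial theorem shows that the non-multilinear part of
$\prod_dL_{j,d}^{k_d}$ has squared $L^2$ norm at most $k!\,|k|^2\epsilon^2$.
Different $k$ give orthogonal terms, so $\norm{R_j}_2\le Cn\epsilon$. As $R_j$
has degree $O(n)$, \eqref{janson} and \eqref{point} show that both
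$\norm{R_j}_p$ and the value of $R_j$ at $(P^{-s_j})$ are $O(e^{-n^2})$. Since
$|S_n|\le Ce^n$, these errors are summable over $j$, and they affect neither the
lower bound nor \eqref{gauss}.

Let $g_j$ be the remaining multilinear polynomial, divided by its value at
$(P^{-s_j})$. Lemma~\ref{compare} gives \eqref{square}. In particular
$\norm{g_j}_p\le C\delta_j^{1/p}$, and \eqref{cg} gives $|g_j(s)|\le C$ for
$\sigma\ge1/2$.
\end{proof}

It remains to turn the $g_j$ into interpolating functions. We do so by
attaching one more prime factor. Put $w_j(s)=(s-1/2-\im t_j)/\delta_j$, and let
$R$ be large. Call $s_l$ a \emph{neighbor} of $s_j$ if $l\ne j$,
$\re w_j(s_l)\ge1/R$, and $|w_j(s_l)|\le R$. Let $b_j$ be the Blaschke product
of the right half-plane whose zeros are the points $w_j(s_l)$ coming from the
neighbors. It has at most $C_R$ factors, and $|b_j(1)|\ge c$ independently of
$R$, by uniform separation. Write
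\[ \Psi_j(w):=\frac{b_j(w)}{b_j(1)}\,e^{1-w}\Big(\frac2{1+w}\Big)^4
=\int_1^\infty h_j(x)e^{-wx}\dif x. \]
Inverting the Laplace transform on the line $\re w=-1/(2R)$, we see that $h_j$,
extended by zero, is in $C^2(\R)$ and that
$|h_j|+|h_j'|+|h_j''|\le C_Re^{-x/(2R)}$. Define
\[ \psi_j(s)=\sum_P\delta_jh_j(\delta_j\log P)(\log P)\,P^{-1/2+\im t_j}P^{-s}. \]
Partial summation in \eqref{pnt} gives
\begin{equation}\label{approx}
\psi_j(s_l)=\Psi_j(w_j(s_l))+O_R(\delta_j^2)
\end{equation}
for all $j$ and $l$. For $\delta_l\le\delta_j$, it also gives
\[ \langle\psi_j,\psi_l\rangle_{\Hp^2}=\delta_j\delta_l\int_{1/\delta_l}^\infty
u\,h_j(\delta_ju)\overline{h_l(\delta_lu)}e^{\im(t_j-t_l)u}\dif u
+O_R(\delta_j\delta_l). \]
After two integrations by parts, the main term is seen to be at most
\[ C_Re^{-\delta_j/(4R\delta_l)}(1+|t_j-t_l|/\delta_j)^{-2}. \]
By separation and $\sum\delta_j<\infty$, the Gram matrix of $(\psi_j)$ has
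bounded absolute row sums. It is therefore bounded on $\ell^2$.

For finitely many nonzero $a_j$, all with $n_j\ge n_0$, set
$Ta=\sum_ja_jg_j\psi_j$. Every prime in $\psi_j$ exceeds every prime in $g_j$.
So if $\psi_{j,P}$ denotes the coefficient of $P^{-s}$ in $\psi_j$, then
\[ Ta=\sum_P\chi_P\sum_ja_j\psi_{j,P}\,g_j \]
is a sum of martingale differences in increasing order of the primes. (This
standard filtration is used also in \cite{chen26}.) Burkholder's square
function inequality \cite{burkholder66}, the bound for the Gram matrix, and
\eqref{square} give
\[ \norm{Ta}_p\le C\Big\|\Big(\sum_P\Big|\sum_ja_j\psi_{j,P}\,g_j\Big|^2
\Big)^{1/2}\Big\|_p\le C_R\norm a_S. \]

Put $A_{lj}=|1+w_j(s_l)|^{-3}$, and consider the part of this matrix with
$n_l-n_j=m$. If $m\ge0$, then separation and \eqref{sparse} give
\[ \sum_jA_{lj}\le C,\qquad
\sum_lA_{lj}\delta_l/\delta_j\le Ce^{(\alpha-1)m+C\sqrt m}. \]
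If $m<0$, both sums are at most $Ce^{2m}$ by separation. By Schur's test, this
part has norm at most $Ce^{-c|m|}$ with respect to $\norm\cdot_S$. Now
$\Psi_j(w_j(s_l))$ equals $1$ if $l=j$ and $0$ if $s_l$ is a neighbor of $s_j$.
In all other cases, either it is $O(A_{lj}/R)$, or it is $O(A_{lj})$ and
$n_l-n_j\ge\log R-1$. Since the $g_j$ are bounded and $g_j(s_j)=1$,
\eqref{approx} shows that, on the points with $n_l\ge n_0$,
\[ \big\|\big((Ta)(s_l)-a_l\big)_l\big\|_S
\le\big(CR^{-c}+C_Re^{-n_0}\big)\norm a_S. \]
We choose first $R$ and then $n_0$ so that the factor is less than $1/2$. A
Neumann series then gives a bounded linear interpolation operator for these
points.

The finitely many points with $\delta_l>e^{-n_0}$ are restored as in
\cite{os08}. The Dirichlet polynomial $B(s)=\prod(1-2^{s_l-s})$, with the
product over these points, vanishes on them and is bounded away from zero on the
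rest of $S$. Choose a Dirichlet polynomial $f_0$, depending linearly on the
data, that solves the finite problem. Then solve
$f_1(s_j)=(a_j-f_0(s_j))/B(s_j)$ for $n_j\ge n_0$, and take $f=f_0+Bf_1$.
Theorem~\ref{main} is proved.

\section{Counting conditions}

Let $\Pi_\lambda$ be a Poisson process of rate $\lambda$, and write
\[ \pi_\lambda(\kappa)=\mathbb P\big(\Pi_\lambda(d)\ge\kappa(d)
\text{ for }1\le d\le n\big). \]

\begin{lemma}\label{poisson}
For all $\kappa$ and $\kappa'$ in $\R^n$,
\[ \pi_q(\kappa)\le\capa_p(\kappa)^2\le
\frac{\pi_1(\kappa+\kappa')}{\pi_{1-q}(\kappa')}. \]
\end{lemma}

\begin{proof}
Let $H$ be the sum of the monomials of order $\kappa$ in
$\exp(q\sum z_d-n/p)$. Then $\Lambda H=\norm H_*^2=\pi_q(\kappa)$, and the lower
bound follows from \eqref{janson} by truncation. Next, let $H'$ be the
corresponding function for $\kappa'$ and the exponent $2/(1-q)$. If $F$ has
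order $\kappa$ and $\norm F_p\le1$, then $FH'$ has order $\kappa+\kappa'$, and
$\norm{FH'}_2^2\le\pi_{1-q}(\kappa')$ by H\"older's inequality. The
Cauchy--Schwarz inequality now gives
\[ |\Lambda F|^2\pi_{1-q}(\kappa')^2=e^{-n}|F(\one)H'(\one)|^2
\le\pi_1(\kappa+\kappa')\,\pi_{1-q}(\kappa'). \qedhere \]
\end{proof}

We turn to Corollary~\ref{count}. The first assertion in (a) is \eqref{sparse}.
By the law of the iterated logarithm, the limit of
$\pi_\lambda\big((\lambda d-A\Theta(d)-C)_{d\le n}\big)$ as $n\to\infty$ is
positive for large $C$ if $A>\sqrt{2\lambda}$, and is zero for every $C$ if
$A<\sqrt{2\lambda}$. Since $\kappa_J(d)\le(q/\alpha)\log M_S(d)$ and
$q\sqrt p=\sqrt{2q}$, the first assertion in (b) follows from
Lemma~\ref{poisson}.

The examples are of Cantor type. Let $\beta_n$ be a nondecreasing
$1$-Lipschitz function on $[0,n]$ with $\beta_n(0)=0$. Choose a set $E_n$ of
integers in $[0,n/\log2-1]$ such that
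\[ |E_n\cap[0,d/\log2)|=\beta_n(d)/\log2+O(1),\qquad 0\le d\le n, \]
and put
\[ S_n=\Big\{\tfrac12+e^{-n}+\im e^{-n}\sum_{k\in E_n}\varepsilon_k2^k:\
\varepsilon_k\in\{0,1\}\Big\}. \]
The union $S$ of these sets, over all large $n$, is bounded and separated. An
interval of length $e^{d-n}$ contains $O(e^{\beta_n(d)})$ ordinates from $S_n$,
and $\kappa_{S_n}=(q/\alpha)\beta_n+O(1)$. Hence $S$ is interpolating if and
only if $\inf_n\capa_p((q/\alpha)\beta_n-C)>0$ for some $C$.

For (a), take $\beta_n(d)=(\alpha n+(A+1)\sqrt n-(n-d))_+$. By the central limit
theorem, the probability that
$\Pi_q(n)\ge(q/\alpha)\beta_n(n)+\sqrt n$ is bounded below. Since $q/\alpha>q$,
the strong law of large numbers shows that, with probability tending to $1$,
\[ \Pi_q(n)-\Pi_q(d)\le(q/\alpha)(n-d)+\sqrt n\quad\text{for all }d\le n. \]
Thus $\pi_q((q/\alpha)\beta_n)\ge c$, and $S$ is interpolating. Also,
$\log M_S(n)\ge\beta_n(n)-O(1)$, as required.

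For (b), take $\beta_n(d)=\alpha d-\alpha\Theta(d)/\sqrt2+O(1)$. Because
$\sqrt{1-q}<1-q/2$, we can choose $A'$ with
$\sqrt{2(1-q)}<A'<\sqrt2-q/\sqrt2$. Use the upper bound in Lemma~\ref{poisson}
with $\kappa=(q/\alpha)\beta_n-C$ and $\kappa'(d)=(1-q)d-A'\Theta(d)-C'$, where
$C'$ is large. The denominator is bounded below, while the numerator tends to
zero for every $C$. So $S$ is not interpolating, and the corollary is proved.

\section{Concluding remarks}

It is natural to ask whether \eqref{cond} could be replaced by a box condition
\[ \sup_Q\sum_{s_j\in Q}\omega\big(\delta_j/\ell(Q)\big)<\infty, \]
where $Q$ runs over the Carleson squares, $\ell(Q)$ is the side length, and
$\omega$ is a nonnegative nondecreasing function. The answer is no. If the
interpolating sequence constructed in Section~6 (with $A\ge0$) satisfies this
condition, then $\sum_de^{\alpha d}\omega(e^{-d})<\infty$. But then the
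non-interpolating sequence constructed there satisfies it as well.

Apart from separation, Section~4 used interpolation only on subsets of single
generations. Hence a bounded separated sequence is interpolating for $\Hp^p$,
$p>2$, as soon as its generations are interpolating with uniformly bounded
constants. This fails for $p=2$, where the generations of any bounded separated
sequence have that property.

The exponent $\alpha$ decreases strictly from $1$ to $0$ as $p$ goes from $2$ to
$\infty$; for $p=4$ it is $\log2$. By Corollary~\ref{count} and \cite{os08}, the
class of bounded interpolating sequences for $\Hp^p$ therefore shrinks strictly
as $p$ increases in $[2,\infty)$. We also note that, by \eqref{sparse} and the
embedding theorem of \cite{chen26}, every such sequence satisfies
$\sum|f(s_j)|^p\delta_j\le C\norm f_p^p$. So Theorem~\ref{main} also describes
the bounded universal interpolating sequences, in the terminology of \cite{os08}.

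Two matters are not settled here. We have no closed formula for $\capa_p$, and
the best constant in Corollary~\ref{count}(b) is only located between
$\alpha/\sqrt2$ and $\alpha\sqrt p$. Moreover, both halves of the proof use
$p>2$ in an essential way, and they give no description for $p<2$.

\end{document}
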